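\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{claim}[lemma]{Claim}
\newcommand{\RE}{\mathrm{RE}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}

\title{Niceness and Exponential Lower Bounds for Random Edge}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
G\"artner and Thomas proved that Random Edge needs $O(n^{i+1})$ expected
steps on an $i$-nice unique sink orientation of the $n$-cube. They left open
whether it is subexponential on all acyclic ones. We show that it is not:
there are acyclic unique sink orientations on which Random Edge takes
$2^{\Omega(n)}$ steps with high probability. The best previous lower bound was
$2^{\Omega(\sqrt{n\log n})}$. We then show, for every $i$, that the worst case
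over $i$-nice acyclic orientations is $2^{\Theta(\min\{n,\,i\log n\})}$.
For each fixed $i$ it is $n^{i+1}$ up to a polylogarithmic factor, so the
exponent in the bound of G\"artner and Thomas is optimal.
\end{abstract}

\section{Introduction}

No pivot rule for the simplex method is known to run in polynomial time.
The randomized rule Random Facet, due to Kalai~\cite{kalai} and to
Matou\v{s}ek, Sharir and Welzl~\cite{msw}, is subexponential. Its analysis
uses very little geometry, and it carries over to a purely combinatorial model.
A \emph{unique sink orientation} (USO)~\cite{stiwat,sw} directs the edges of
the $n$-cube so that each face has exactly one sink. On acyclic USO (AUSO),
Random Facet finds the global sink in at most $e^{2\sqrt n}$ expected
steps~\cite{g02}. Hansen and Zwick~\cite{hz26} recently gave an algorithm that
needs only $e^{\sqrt{(2+o(1))n}}$.

\emph{Random Edge} (RE) is a simpler rule: it leaves the current vertex along
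a uniformly random outgoing edge. Morris~\cite{morris} showed that a cyclic
USO can hold it for $n^{\Omega(n)}$ steps. On AUSO, the best upper bound is
$O(1.8^n)$~\cite{hpz}. Matou\v{s}ek and Szab\'o~\cite{ms} proved a lower bound
of $2^{\Omega(n^{1/3})}$, which Hansen and Zwick~\cite{hz16} raised to
$2^{\Omega(\sqrt{n\log n})}$. To our knowledge this has remained the record,
and it has been open whether RE is subexponential on AUSO.

G\"artner and Thomas~\cite{gt} approached the question through
\emph{niceness}, a parameter proposed by Welzl~\cite{welzl}. A USO is $i$-nice
if, from each vertex other than the sink, some path of at most $i$ steps
freezes a further coordinate for good. They proved that RE then takes
$O(n^{i+1})$ expected steps, and that the largest niceness of an AUSO is $n-2$
for $n\ge4$. They observed that their bound for RE is attained for $i=1$, and
that the constructions of~\cite{ms,hz16} miss it by at most a logarithmic
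factor in the exponent. They closed with the problem of finding either an
exponential lower bound or a subexponential upper bound for RE.

In Section~\ref{sec:exp} we solve this problem. We construct AUSO on which RE,
from a random starting vertex, takes $2^{\Omega(n)}$ steps with probability
$1-2^{-\Omega(n)}$. The construction also answers the questions on layered
AUSO that were raised in~\cite{hz16} and repeated in~\cite{gt}. In
Section~\ref{sec:nice} we use it as a building block to obtain lower bounds for
every value of the niceness. The resulting picture for AUSO is as follows.

\begin{center}
\begin{tabular}{l|l|l}
Niceness & Lower bound (this paper) & Upper bound\\ \hline
$i$ fixed & $n^{i+1}/(\log n)^{O(i)}$ & $O(n^{i+1})$ \cite{gt}\\
$i=n^{o(1)}$ & $n^{(1-o(1))(i+1)}$ & $O(n^{i+1})$ \cite{gt}\\
$i\le n/\log n$ & $n^{\Omega(i)}$ & $O(n^{i+1})$ \cite{gt}\\
$i\ge n/\log n$ & $2^{\Omega(n)}$ & $O(1.8^n)$ \cite{hpz}
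\end{tabular}
\end{center}

Several of our tools come from earlier work. We reverse disjoint faces of a
uniform orientation. This is an instance of the reorientation technique of
Schurr and Szab\'o~\cite{ss}, and for edges it gives the flip-matching
orientations counted in~\cite{mat}. In Section~\ref{sec:nice}, a long walk in
one factor of a product keeps changing the orientation of the other factor.
This idea is due to Matou\v{s}ek and Szab\'o~\cite{ms}. Delay gadgets for RE
appear in~\cite{fhz,hz16}. The main difference from~\cite{ms,hz16} is that
those recursive constructions spend a fresh block of coordinates on each
level, whereas ours reuses the same coordinates in exponentially many phases.

\section{Preliminaries}\label{sec:prelim}

We follow the notation of~\cite{gt}. For a finite set $A$ of coordinates, the
cube $Q^A$ has the subsets of $A$ as its vertices, and $Q^n=Q^{[n]}$.
Symmetric difference is written $\oplus$, and
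$F_{J,v}=\{u: u\oplus v\subseteq J\}$ is the face through $v$ spanned by $J$.
A directed edge is \emph{forward} if it adds a coordinate and \emph{backward}
if it deletes one. The \emph{outmap} $s(v)$ is the set of coordinates of the
edges leaving $v$. The \emph{uniform orientation towards} $z$ has outmap
$s(v)=v\oplus z$. We write $\log$ for the binary logarithm.

\begin{lemma}[\cite{sw}; for (b) see \cite{gt}]\label{lem:basic}
(a) A map $s$ is the outmap of a USO if and only if
$(s(u)\oplus s(v))\cap(u\oplus v)\ne\emptyset$ for all $u\ne v$.
(b) In a USO, if $z$ is the sink of a face containing $v$, then there is a
directed path of length $|v\oplus z|$ from $v$ to $z$.
\end{lemma}

\begin{lemma}[\cite{ss}]\label{lem:ss}
(a) Let $A,B$ be disjoint, let $\tilde s$ be an AUSO on $Q^A$, and for each
$u\in Q^A$ let $s_u$ be an AUSO on $Q^B$. Then
$s(v)=\tilde s(v\cap A)\cup s_{v\cap A}(v\cap B)$ is an AUSO on $Q^{A\cup B}$.
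(b) If no edge leaves a face of an AUSO, then replacing the orientation of
this face by any AUSO gives an AUSO.
\end{lemma}

In the situation of (a) we say that $s_u$ is \emph{placed over} $u$.

\paragraph{Reachmap and niceness.}
The \emph{reachmap} $r(v)$ is the union of $s(u)$ over all vertices $u$
reachable from $v$, including $v$. A USO is \emph{$i$-nice} if every vertex $v$
other than the sink has a directed path of length at most $i$ to a vertex $u$
with $r(u)\subsetneq r(v)$. Let $\RE(n,i)$ be the largest expected number of
steps of RE, over all $i$-nice AUSO on $Q^n$ and all starting vertices. It is
nondecreasing in $i$. By acyclicity and~\cite{gt},
\begin{equation}\label{eq:upper}
\RE(n,i)\le 2^n \qquad\text{and}\qquad \RE(n,i)=O(n^{i+1}).
\end{equation}

A set $\cC$ of vertices is \emph{closed} if no edge leaves it. If $\cC$ is
closed in a USO and $u\in\cC$, then every $v$ has a directed path of length at
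most $|u\oplus v|$ into $\cC$. Indeed, the sink of $F_{u\oplus v,v}$ is
reachable from $u$, so it lies in $\cC$, and Lemma~\ref{lem:basic}(b) applies.
A \emph{down-set} is a family of vertices that contains all subsets of its
members.

\paragraph{Stable maps.}
A map $U:Q^A\to 2^A$ is \emph{stable} if, for every $v$, it is constant on the
face $F_{U(v),v}$. We associate with it the outmap $s(v)=v\oplus U(v)$.
Thus, at $v$, the coordinates in $U(v)$ can only be added, and all others can
only be deleted.

\begin{lemma}\label{lem:stable}
Let $U$ be stable.
\begin{enumerate}
\item[(a)] The outmap $s(v)=v\oplus U(v)$ defines a USO $\psi_U$.
\item[(b)] Every directed cycle of $\psi_U$ has two forward edges whose tails
have different values of $U$.
\item[(c)] A down-set $\cC$ is closed if $v\cup U(v)\in\cC$ for all $v\in\cC$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $(s(u)\oplus s(v))\cap(u\oplus v)=\emptyset$, then
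$u\oplus v\subseteq U(u)\oplus U(v)$. So the faces $F_{U(u),u}$ and
$F_{U(v),v}$ meet. Stability gives $U(u)=U(v)$, and hence $u=v$. This proves
(a). A cycle traverses each of its coordinates in both directions. Let $v$ be
the tail of one of its forward edges. If all such tails have the value $U(v)$,
then the cycle lies in $F_{U(v),v}$, where every edge is forward. This is
impossible, which proves (b). For (c), every out-neighbor of $v$ is a subset
of $v\cup U(v)$.
\end{proof}

\section{An exponential lower bound for AUSO}\label{sec:exp}

\begin{theorem}\label{thm:exp}
There is a constant $c>0$ such that, for all sufficiently large $n$, some AUSO
on $Q^n$ has the following property. Started at a uniformly random vertex,
Random Edge makes at least $2^{cn}$ steps with probability at least
$1-2^{-cn}$.
\end{theorem}

The walk will be attracted by a sequence of sparse, almost disjoint sets
$B_1,B_2,\ldots$ While it moves towards $B_t$, it still contains many elements
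of $B_{t-1}$, and these identify the current phase. When most of them are
gone, the target switches to $B_{t+1}$.

\subsection{The construction}

Let $m$ be the largest multiple of $8$ with $300m\le n$, and let
$T=\lfloor e^{m/10^4}\rfloor-2$. We need $m$-element sets
$B_{-1},B_0,\ldots,B_T\subseteq[n]$ such that any three consecutive ones are
pairwise disjoint and
\[
|B_t\cap B_{t'}|\le m/48\qquad\text{for all } t\ne t'.
\]
They exist by the usual random coding argument. Identify $300m$ of the
coordinates with $[m]\times[100]\times\mathbb Z_3$, and put
$B_t=\{(j,b_t(j),t\bmod 3):j\in[m]\}$ for independent uniform words
$b_t\in[100]^m$. By Hoeffding's inequality, two words agree in more than $m/48$
places with probability at most $e^{-2m/10^4}$. There are fewer than
$e^{2m/10^4}$ pairs, so a suitable choice exists.

For $1\le t\le T$, let $G_t$ be the set of vertices $v$ with
\begin{equation}\label{eq:G}
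|v\cap B_{t-1}|>\frac m8,\qquad
|v\cap B_{t-2}|\le\frac m8,\qquad
|v\setminus(B_{t-2}\cup B_{t-1}\cup B_t)|\le\frac m{16}.
\end{equation}
Put $U(v)=B_t$ if $v\in G_t$, and $U(v)=\emptyset$ if $v$ lies in no $G_t$.

\begin{lemma}\label{lem:auso}
The map $U$ is well defined and stable, and $\psi_U$ is an AUSO.
\end{lemma}
\begin{proof}
Let $t<t'$ and $v\in G_{t'}$. We claim that $|v\cap B_{t-1}|\le m/8$. For
$t'=t+1$ this is the second condition in~\eqref{eq:G}. For $t'\ge t+2$, the
index $t-1$ differs from $t'-2$, $t'-1$ and $t'$, so
\[
|v\cap B_{t-1}|\le \frac m{16}+3\cdot\frac m{48}=\frac m8.
\]
Hence no member of $G_t$ is a subset of a member of $G_{t'}$. In particular,
the sets $G_t$ are disjoint. The conditions~\eqref{eq:G} do not involve the
coordinates in $B_t$, so $U$ is stable.

Let $\lambda(v)$ be the largest $t$ such that $v$ is a subset of a member of
$G_t$, or $0$ if there is none. We have just seen that $\lambda=t$ on $G_t$.
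A backward edge cannot decrease $\lambda$, and a forward edge has both ends in
the same $G_t$. So $\lambda$ is constant on any directed cycle, and all forward
edges of the cycle start in the same $G_t$. By Lemma~\ref{lem:stable}(b), there
is no cycle.
\end{proof}

\subsection{The behavior of Random Edge}

Call $v\in G_t$ \emph{fresh} if $|v\cap B_{t-1}|\ge 5m/8$.

\begin{lemma}\label{lem:phase}
Let $t<T$, and start RE at a fresh vertex $v\in G_t$. With probability at least
$1-3e^{-m/2048}$, the first vertex it visits outside $G_t$ is a fresh vertex of
$G_{t+1}$.
\end{lemma}
\begin{proof}
Until it leaves $G_t$, the walk flips the coordinates of $v\oplus B_t$ one by
one, in uniformly random order. We generate this order by independent uniform
labels in $[0,1]$. Let $v(\theta)$ arise from $v$ by flipping the coordinates
with label at most $\theta$. The last two conditions of~\eqref{eq:G} hold for
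every $v(\theta)$. So the walk leaves $G_t$ at the first value $\theta^*$ with
$|v(\theta^*)\cap B_{t-1}|=m/8$.

Let $u=v(3/4)$, and note that $|v\setminus(B_{t-1}\cup B_t)|\le 3m/16$.
The three numbers
\[
|u\cap B_{t-1}|,\qquad |u\setminus(B_{t-1}\cup B_t)|,\qquad |B_t\setminus u|
\]
are binomial with at most $m$ trials each. Their means are at least $5m/32$, at
most $3m/64$, and at most $m/4$, respectively. Apply Hoeffding's inequality
with deviation $m/64$. With probability at least $1-3e^{-m/2048}$, the first
number exceeds $m/8$, the second is at most $m/16$, and the third is at most
$3m/8$.

In that case $\theta^*>3/4$. The last two numbers do not increase with
$\theta$, so $v^*=v(\theta^*)$ satisfies
\[
|v^*\cap B_t|\ge\frac{5m}8,\qquad |v^*\cap B_{t-1}|=\frac m8,\qquad
|v^*\setminus(B_{t-1}\cup B_t)|\le \frac m{16}.
\]
Thus $v^*$ is a fresh vertex of $G_{t+1}$.
\end{proof}

\begin{lemma}\label{lem:long}
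There is a constant $c_0\in(0,1)$ such that the following holds for large $n$.
Start RE on $\psi_U$ within Hamming distance $c_0n$ of $B_0$. With probability
at least $1-2^{-c_0n}$, the first $\lceil 2^{c_0n}\rceil$ vertices of the walk
all have outdegree at least $c_0n$.
\end{lemma}
\begin{proof}
Every vertex within distance $m/16$ of $B_0$ is a fresh vertex of $G_1$. By
Lemma~\ref{lem:phase}, the walk passes through $G_1,\ldots,G_T$ without
visiting any other vertex in between, except with probability
$3Te^{-m/2048}\le 3e^{-m/3000}$. A vertex $v\in G_t$ has outdegree more than
$m/8$, because $v\cap B_{t-1}\subseteq s(v)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exp}]
Construct $\psi_U$ on $n'=\lfloor n/2\rfloor$ coordinates, and let $Y$ be the
set of remaining coordinates. Orient $Q^Y$ uniformly towards $\emptyset$. Place
$\psi_U$ over $\emptyset$, and place the uniform orientation towards $B_0$ over
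every other vertex of $Q^Y$. This is an AUSO by Lemma~\ref{lem:ss}(a).

Let $v$ be the random starting vertex. Until it has lost all its coordinates in
$Y$, the walk flips the coordinates of $v\oplus B_0$ in random order. Use
labels as above, and call a coordinate \emph{late} if it lies in $v\oplus B_0$
and has label greater than $1-c_0/2$. Coordinates are late independently, each
with probability $c_0/4$. With probability $1-2^{-\Omega(n)}$, at least one
coordinate in $Y$ and at most $c_0n'$ others are late. Then the walk enters the
copy of $\psi_U$ within distance $c_0n'$ of $B_0$, and Lemma~\ref{lem:long}
applies.
\end{proof}

\subsection{Layered AUSO}

Hansen and Zwick~\cite{hz16} describe the limits of their method by a
generalization of niceness, which we use in the following form. An AUSO is
\emph{$(k,\ell)$-layered} if its vertices can be split into $k$ ordered layers
so that no edge leads to a higher layer, and every vertex has a directed path
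of length at most $\ell$ to a lower layer or to the sink. They asked whether
some AUSO is not $(2^{O(\sqrt{n\log n})},O(\sqrt{n/\log n}))$-layered, and
whether all AUSO are $(c^n,dn/\log n)$-layered for small constants $c,d$
(see also~\cite{gt}). The next theorem answers the first question positively.
It answers the second negatively for all $c$ close enough to $1$ and all $d$.

\begin{theorem}
There is a constant $c_1>0$ such that, for large $n$, the AUSO $\psi_U$ is not
$(k,\ell)$-layered for any $k\le 2^{c_1n}$ and $\ell\le c_1n$.
\end{theorem}
\begin{proof}
Call $v\in G_t$ \emph{full} if $B_{t-1}\subseteq v$. A directed path of length
at most $m/2$ from a full vertex stays in $G_t$, so it does not reach the sink.
For $t<T$, every vertex of $G_t$ can reach a full vertex of $G_{t+1}$: add all
of $B_t$, delete everything outside $B_{t-1}\cup B_t$, and then delete elements
of $B_{t-1}$ until $m/8$ remain. So if $\ell\le m/2$, each full vertex of $G_t$
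lies in a strictly higher layer than some full vertex of $G_{t+1}$. Since $B_0$
is a full vertex of $G_1$, there are at least $T$ layers.
\end{proof}

\section{Random Edge on $i$-nice AUSO}\label{sec:nice}

\begin{theorem}\label{thm:nice}
(a) There is a constant $C$ such that, for all $n\ge2$ and $i\ge1$,
\[
\RE(n,i)\ \ge\ \Bigl(\frac{n}{C\,(i\log n)^3}\Bigr)^{i+1}.
\]
(b) As $n\to\infty$, we have $\RE(n,i)=2^{\Theta(\min\{n,\,i\log n\})}$,
uniformly for $1\le i\le n$.
\end{theorem}

For $i=1$, part (a) is known: Klee--Minty cubes are $1$-nice~\cite{gt}, and RE
can take $\Omega(n^2)$ steps on them~\cite{bp}. From now on, $i\ge2$.
We first describe a product that lets RE alternate rapidly between two
orientations. We then apply it to large and to small $i$.

\subsection{Alternating between two orientations}\label{sec:alt}

Let $\beta_0,\beta_1$ be AUSO on a cube $Q^W$. An \emph{$i$-chain} for them is
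a sequence
\[
Q^W=\cC_0\supseteq\cC_1\supseteq\dots\supseteq\cC_M=\{\emptyset\}
\]
of sets that are closed in both orientations, such that each
$x\in\cC_{j-1}\setminus\cC_j$ satisfies one of the following.
\begin{enumerate}
\item[(A)] $x$ is at Hamming distance $1$ from $\cC_j$.
\item[(B)] $x$ is within Hamming distance $i$ of $\cC_j$, and it contains a
coordinate that belongs to no member of $\cC_j$.
\end{enumerate}

Suppose that we have an $i$-chain with $|W|+M\le n/2$. Take $M$ new coordinates
$\phi_1,\ldots,\phi_M$, called \emph{flags}, and a set $Y$ of $n-|W|-M$ further
coordinates. We write a vertex of the resulting $n$-cube as $(f,x,y)$, where
$f\subseteq Y$, $x\subseteq W$, and $y$ is a set of flags. Define an
orientation $\psi$ in four steps.
\begin{enumerate}
\item Orient $Q^Y$ as in Lemma~\ref{lem:long}. We call this the \emph{driver}.
\item Over $f$, place $\beta_{|f|\bmod 2}$.
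\item Over $(f,x)$, place the uniform orientation towards
$\{\phi_j:x\notin\cC_j\}$.
\item No edge leaves the face $x=y=\emptyset$. Reorient this face uniformly
towards $\emptyset$.
\end{enumerate}

\begin{lemma}\label{lem:isnice}
The orientation $\psi$ is an $i$-nice AUSO.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:ss}, it is an AUSO, and its sink is $\emptyset$. So
$v\subseteq r(v)$ for every vertex $v$. Given $v=(f,x,y)\ne\emptyset$, it
suffices to find a vertex $u$ at directed distance at most $i$, and a
coordinate in $r(v)$ that belongs to no vertex reachable from $u$.

If $x=\emptyset$, delete a flag or, if there is none, an element of $f$. The
deleted coordinate never returns. Otherwise let
$x\in\cC_{j-1}\setminus\cC_j$. Once the second component is in $\cC_j$, it
stays there. In case (B), we get there in at most $i$ steps, and we use the
coordinate named in (B). In case (A), we get there in one step and then delete
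$\phi_j$ if it is present. This takes at most $2\le i$ steps, and $\phi_j$
never returns. Moreover $\phi_j\in r(v)$, since either $\phi_j\in v$ or
$\phi_j\in s(v)$.
\end{proof}

We run RE in continuous time. Each coordinate has an independent Poisson clock
of rate $1$. When the clock rings, the coordinate is flipped if it is outgoing.
The sequence of visited vertices is then the walk of RE. We will use the tail
bound $\Pr[\mathrm{Poisson}(\lambda)\ge a]\le e^{-\lambda}(e\lambda/a)^a$ for
$a>\lambda$.

Let $f(t)$ be the walk on the driver alone, started at $B_0$, and call
$\eps(t)=|f(t)|\bmod2$ the \emph{parity} at time $t$. We start the walk on
$\psi$ with first component $B_0$. As long as $x\ne\emptyset$, the first
component equals $f(t)$, and $x$ moves according to $\beta_{\eps(t)}$.
For a constant $\gamma$ to be fixed now, say that the parity is
\emph{$w$-fair on $[0,T]$} if each of its two values occupies at least a
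$\gamma$-fraction of every subinterval of length at least $w/n$.

\begin{lemma}\label{lem:fair}
There is a constant $\gamma\in(0,1/2)$ such that, for $w\ge6$ and
$T\le2^{\gamma n}$, the parity is $w$-fair on $[0,T]$ with probability at least
$1-o(1)-2nTe^{-\gamma w}$.
\end{lemma}
\begin{proof}
Put $\delta=c_0/2$, $p=(1-e^{-\delta/2})/e$ and $\gamma=p/16$. The expected
number of rings in $[0,T]$ is at most $n2^{\gamma n}=o(2^{\delta n})$. By
Lemma~\ref{lem:long}, with probability $1-o(1)$ the vertex $f(t)$ has outdegree
at least $\delta n$ throughout $[0,T]$.

Cut time into slots of length $1/n$, and fix $\eps\in\{0,1\}$. Call a slot
\emph{good} if the parity equals $\eps$ throughout its second half, or if the
driver's outdegree is below $\delta n$ at its start. Given the past, a slot is
good with probability at least $p$. Indeed, if the parity is $\eps$ at the
start, it suffices that the driver does not move. Otherwise it suffices that
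the driver moves in the first half and then rests for time $1/n$.

By Chernoff's bound, $k=\lceil w/2\rceil$ consecutive slots include fewer than
$pk/2$ good ones with probability at most $e^{-pk/8}\le e^{-\gamma w}$. Take a
union bound over $\eps$ and the first slot. Outside the exceptional events,
each parity occupies a $p/8$-fraction of every interval of length $w/n$,
because such an interval contains $k$ consecutive slots. At least half of any
longer interval is covered by disjoint intervals of length $w/n$.
\end{proof}

Below we condition on clocks of $Y$ that give a fair parity. The clocks of $W$
are independent of them. A $w$-fair parity changes in every interval of length
$w/n$. So if $x\neq\emptyset$ up to a time $t\le T$, then RE makes at least
$\lfloor tn/w\rfloor$ steps.

\subsection{Large niceness}

\begin{lemma}\label{lem:large}
For $n^{1/4}\le i\le n/3$, we have
$\RE(n,i)\ge2^{\Omega(\min\{n,\,i\log i\})}$.
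\end{lemma}
\begin{proof}
Let $W$ consist of two halves $W^0,W^1$ of size $k=\lfloor i/2\rfloor$. For
$\eps\in\{0,1\}$, order $W$ with $W^{1-\eps}$ before $W^\eps$. Let $U_\eps(x)$
be the set of coordinates that come after the first element of $x$, and let
$U_\eps(\emptyset)=\emptyset$. This map is stable. The first element never
moves to an earlier position along an edge, so $\beta_\eps=\psi_{U_\eps}$ is
acyclic by Lemma~\ref{lem:stable}(b). The pair $Q^W\supseteq\{\emptyset\}$ is
an $i$-chain by (B), so Lemma~\ref{lem:isnice} applies.

Start at $x=W$. Only the first element of $x$ can be deleted, so the deletion
times are an initial part of a Poisson process of rate $1$. Let $T$ be the
largest multiple of $\sqrt k$ not exceeding $\min\{k^{k/20},2^{\gamma n}\}$.
By Lemma~\ref{lem:fair}, the parity is $n$-fair on $[0,T]$ with probability
$1-o(1)$. Cut $[0,T]$ into intervals of length $\sqrt k$. A coordinate of
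$W^\eps$ is \emph{idle} in an interval if it does not ring there at a moment
of parity $\eps$.

An interval has at least $k/4$ deletions with probability at most
$(4e/\sqrt k)^{k/4}$. It has at least $k/2$ idle coordinates with probability
at most $4^ke^{-\gamma k^{3/2}/2}$. Both bounds are below $k^{-k/10}$ for large
$n$. So with probability $1-o(1)$, neither event occurs in any interval.

Suppose that $x$ nevertheless becomes disjoint from one of the halves, and
consider the first such moment. Before it, a coordinate of $W^\eps$ is present
after each of its rings at parity $\eps$. Hence every missing coordinate was
deleted in the current or the previous interval, or was idle in the previous
one. So fewer than $k$ coordinates are missing, a contradiction. Thus
$x\ne\emptyset$ on $[0,T]$, and RE makes at least $\lfloor T\rfloor$ steps.
\end{proof}

\subsection{Small niceness}

Here we prove Theorem~\ref{thm:nice}(a). The idea is as follows. The $i$ steps
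that freeze a coordinate will be the deletion of one \emph{trigger} and of the
$i-1$ elements of a \emph{key}. The trigger is deleted about once per time
unit. Its deletion unlocks a block of almost $n$ \emph{tokens}. As soon as a
few of these have been added, the key is protected again and the next trigger
takes over. So the key is exposed only for roughly a $1/n$-fraction of the
time, and it lasts for time roughly $n^{i-1}$. We repeat this in almost $n$
\emph{stages}, while the driver makes about $n$ steps per time unit. Each stage
begins by burning a \emph{fuse}, which gives the walk time to reset.

Put
\[
w=\Bigl\lceil\frac{(i+3)\ln n}{\gamma}\Bigr\rceil,\quad h=10w,\quad
m=\Bigl\lfloor\frac n{100h}\Bigr\rfloor,\quad \tau=\frac{16w}{\gamma m},\quad
\mu=2h\tau.
\]
There is nothing to prove if $n\le C(i\log n)^3$. So, by choosing $C$ large, we
may assume that $n$ and $m$ are large and that
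\[
\mu\le\min\{1/100,\ C(i\log n)^3/n\}.
\]
We will show that $\RE(n,i)\ge\mu^{-(i+1)}$.

\paragraph{The coordinates.}
Positions $q$ are taken modulo $2h$. The set $W$ consists of the following
disjoint parts.
\begin{itemize}
\item For each position $q$, a block $P_q=P_q^0\cup P_q^1$ of tokens, with
$|P_q^0|=|P_q^1|=m$. The elements of $P^\eps=\bigcup_qP_q^\eps$ are the tokens
of \emph{type} $\eps$.
\item For each stage $l\in[m]$, an ordered fuse
$D_l=\{d_{l,1},\ldots,d_{l,h}\}$, a key $K_l$ of size $i-1$, and a trigger
$a_{l,q}$ for each position $q$.
\end{itemize}
Thus $|W|\le8hm\le0.08n$. Define
\begin{align*}
Z_l&=D_{l+1}\cup\dots\cup D_m,\\
A_{l,q}&=\{a_{l,q+1},\ldots,a_{l,q+h-1}\},\\
E_{l,q}&=P_{q-h}\cup\dots\cup P_{q-1}\cup A_{l,q}\cup Z_l,\\
V_{l,q}&=E_{l,q}\cup\{a_{l,q}\}\cup K_l,\\
J_l&=P_{-1}\cup\{a_{l,0}\}\cup A_{l,0}\cup K_l\cup Z_l\ \subseteq\ V_{l,0}.
\end{align*}
We also use $Z_0$ and $E_{0,q}$, with $A_{0,q}=\emptyset$. The \emph{tops} of
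stage $l$ are the sets $D_l\cup J_l$, $E_{l-1,q}$ and $V_{l,q}$, for all $q$.
Let $\cR_l$ consist of all subsets of the tops of stages $l,\ldots,m$, and let
$\cR_{m+1}$ consist of all subsets of the sets $E_{m,q}$. For
$\cL_l=\cR_l\setminus\cR_{l+1}$ we have
\begin{equation}\label{eq:L}
x\in\cL_l\iff x\text{ is a subset of a top of stage $l$, but of no }E_{l,q}.
\end{equation}
Indeed, each $E_{l,q}$ lies in $\cR_{l+1}$. Any other top of a later stage
meets a top of stage $l$ only in $Z_l$ and in tokens from $h$ consecutive
blocks. Such an intersection is contained in some $E_{l,q}$.

\paragraph{The two orientations.}
In stage $l$, we say that $x$ has \emph{head} $q$ if
$a_{l,q}\in x\subseteq V_{l,q}$. Since there are $2h$ positions, $x$ has at most
one head. Put $U_\eps(x)=\emptyset$ if $x$ lies in no $\cL_l$. For $x\in\cL_l$,
put $U_\eps(x)=Z_l\cup U'$, where $U'$ is given by the following cases.
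\begin{enumerate}
\item[(R)] $x$ meets $D_l$, and $d_{l,j}$ is the first element of $x\cap D_l$.
Then $U'=\{d_{l,j+1},\ldots,d_{l,h}\}\cup J_l$ if $x\subseteq D_l\cup J_l$, and
$U'=\{d_{l,j+1},\ldots,d_{l,h}\}$ otherwise.
\item[(S)] $x$ has head $q$ and meets $P_{q-1}^{1-\eps}$. Then
$U'=P_{q-1}^\eps\cup A_{l,q}\cup K_l$.
\item[(X)] $x$ has head $q$, misses $P_{q-1}^{1-\eps}$, and meets both
$P^{1-\eps}$ and $K_l$. Then $U'=P_{q-1}^\eps\cup A_{l,q}$.
\item[(O)] In all other cases, $U'=\emptyset$.
\end{enumerate}
Case (R) is the reset. The key is safe in case (S) and exposed in case (X).

\begin{claim}\label{cl:structure}
The maps $U_0,U_1$ are stable, and the orientations
$\beta_\eps=\psi_{U_\eps}$ are AUSO. They have an $i$-chain of length
$M\le4|W|$ that includes every $\cR_l$.
\end{claim}
\begin{proof}
\emph{Stability.} All tops of stage $l$, and all sets $E_{l,q}$, contain $Z_l$.
By~\eqref{eq:L}, flipping coordinates in $Z_l$ affects neither membership in
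$\cL_l$ nor the value of $U'$.

In case (R), $x\cup U'$ lies in $D_l\cup J_l$ or in some $E_{l-1,q}$. Flipping
coordinates in $U'$ preserves the first element of $x\cap D_l$, and it
preserves whether $x\subseteq D_l\cup J_l$. As no $E_{l,q}$ meets $D_l$, we stay
in $\cL_l$.

In cases (S) and (X), flipping coordinates in $U'$ preserves the stated
conditions. These conditions imply $x\in\cL_l$ by~\eqref{eq:L}: no $E_{l,q'}$
meets $K_l$, and none contains both $a_{l,q}$ and a token of $P_{q-1}$.

\emph{The chain.} To \emph{ban} a coordinate means to discard all vertices that
contain it. The chain starts with the sets $\cR_1\cup\{x:|x|\le j\}$ for
$j=|W|,\ldots,0$. For $l=1,\ldots,m$, it continues from $\cR_l$ by banning
$d_{l,1},\ldots,d_{l,h}$ and then the triggers of stage $l-1$, one at a time.
Call the result $\cV_l$. It contains $\cR_{l+1}$, and we pass to $\cR_{l+1}$ in
a single step. From $\cR_{m+1}$, we ban all coordinates one at a time. The
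length is at most $3|W|+m\le4|W|$.

All these sets are down-sets. If $x\in\cL_l$, then $x\cup U_\eps(x)\in\cL_l$,
and the two vertices are discarded in the same step. So all the sets are
closed, by Lemma~\ref{lem:stable}(c).

Condition (A) holds in every step, except possibly those from $\cV_l$ to
$\cR_{l+1}$. A vertex $x\in\cV_l\setminus\cR_{l+1}$ is a subset of some
$V_{l,q}$. Removing $K_l\cup\{a_{l,q}\}$, a set of size $i$, takes it into
$\cR_{l+1}$. No member of $\cR_{l+1}$ meets $K_l$. So $x$ satisfies (B) if it
meets $K_l$, and (A) otherwise.

\emph{Acyclicity.} The vertices of a cycle in $\beta_\eps$ are all discarded in
the same step of the chain. The cycle has a forward edge, so it lies in some
$\cL_l$. It does not use $Z_l$, since these coordinates are never deleted in
$\cL_l$.

Suppose that the cycle meets case (R). Then all its vertices are in case (R),
with the same $j$. Coordinates outside $D_l\cup J_l$ are never added there, so
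they do not change on the cycle. Hence $U_\eps$ is constant on the cycle,
contrary to Lemma~\ref{lem:stable}(b).

Otherwise, every forward edge of the cycle starts in case (S) or (X). No token
of type $1-\eps$ is added, so $X=x\cap P^{1-\eps}$ is constant on the cycle, and
it is nonempty. Let $X$ meet $P_p$. The heads that occur on the cycle are then
among $p+1,\ldots,p+h$. Let $q$ be the first of them in this order. The trigger
$a_{l,q}$ lies neither in $A_{l,q}$ nor in $V_{l,q'}$ for a later $q'$ in this
list. So it is never added on the cycle, it is present throughout, and $q$ is
the only head. Now $X$ and $q$ determine $U_\eps$ at the tails of all forward
edges, again contrary to Lemma~\ref{lem:stable}(b).
\end{proof}

As $|W|+M\le0.4n$, Lemma~\ref{lem:isnice} gives an $i$-nice AUSO on $Q^n$.

\paragraph{The walk.}
Put $T_0=\frac w{10}\mu^{-(i-1)}$ and $T=mT_0$. Then $10w\le T_0\le n^i$ and
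$T\le n^{i+1}\le2^{\gamma n}$. Since $e^{-\gamma w}\le n^{-(i+3)}$,
Lemma~\ref{lem:fair} shows that the parity is $w$-fair on $[0,T]$ with
probability $1-o(1)$. We condition on such a parity.

Start at $x=Z_0$, and let $\sigma_l$ be the first time at which $x\in\cR_l$.
No element of $Z_l$ is deleted while $x\in\cL_l$. By induction, $x$ contains
$Z_{l-1}=D_l\cup Z_l$ at time $\sigma_l$ and lies in $\cL_l$, for every
$l\le m$. Also, $x\ne\emptyset$ before time $\sigma_{m+1}$.

\begin{claim}\label{cl:stage}
Let $l\le m$. Given any history up to time $\sigma=\sigma_l\le T/2$, the
probability that $\sigma_{l+1}<\sigma+T_0$ is at most $1/5$.
\end{claim}
\begin{proof}
Starting at time $\sigma$, wait successively for a ring of
\[
d_{l,1},\ \ldots,\ d_{l,h},\ a_{l,0},\ a_{l,1},\ a_{l,2},\ \ldots
\]
Call these rings \emph{ticks}. They form a Poisson process of rate $1$, which is
independent of the clocks of $K_l$. An \emph{alarm time} is a moment at most
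$\tau$ after a tick. We consider four events. All intervals in them are
subintervals of $[\sigma,\sigma+T_0]$.
\begin{enumerate}
\item[(E1)] Every clock of $W$ rings in every interval of length $w$.
\item[(E2)] Every interval of length $2w$ contains fewer than $h$ ticks.
\item[(E3)] For all $q$ and $\eps$, every interval of length $\tau$ contains a
moment of parity $\eps$ at which some token of $P_q^\eps$ rings, and after which
this token is silent for one time unit.
\item[(E4)] There is no interval of length $w$ in which every element of $K_l$
rings at an alarm time.
\end{enumerate}

\emph{The events are likely.} For (E1), use a grid of intervals of length
$w/2$. A given clock misses a given one with probability $e^{-w/2}$. For (E2),
use intervals of length $4w$ that start $2w$ apart. Each contains at least
$h=10w$ ticks with probability at most $e^{-3w}$.

For (E3), use a grid of intervals $[t,t+\tau/2]$, and note that
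$\tau/2\ge w/n$. Consider the event that a given token of $P_q^\eps$ rings
exactly once in $[t,t+2]$, and does so in $[t,t+\tau/2]$ at parity $\eps$. By
fairness, its probability is at least $\gamma\tau/(2e^2)$. So all $m$ tokens fail
with probability at most $\exp(-\gamma\tau m/(2e^2))\le e^{-w}$. Altogether,
(E1)--(E3) fail with probability $O(n^{i+2}e^{-w/2})=o(1)$.

For (E4), fix ticks that satisfy (E2). Every interval of length $w$ lies in one
of at most $T_0/w$ intervals $[\sigma+jw,\sigma+(j+2)w]$. In each of these, the
alarm times up to $\sigma+T_0$ have measure at most $2h\tau=\mu$. So (E4) fails
with probability at most $(T_0/w)\mu^{i-1}=1/10$.

It remains to show that (E1)--(E4) imply $\sigma_{l+1}\ge\sigma+T_0$. We only
consider times up to $\sigma+T_0$.

\emph{The reset.} Case (R) applies until the $h$-th tick, at time $t_0$, when
the last element of $D_l$ is deleted. If $t_0\ge\sigma+T_0$, we are done. By
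(E2), $t_0>\sigma+2w$. By (E1), all coordinates outside $D_l\cup J_l$ are gone
at time $\sigma+w$, and then all of $J_l$ is present at time $\sigma+2w$. Hence
$x=J_l$ at time $t_0$.

\emph{The invariant.} Let $q(t)$ be the number of ticks in $(t_0,t]$. We show
that, from $t_0$ until $x$ first becomes disjoint from $K_l$,
\begin{center}
$x$ has head $q(t)$ and contains tokens of both types.
\end{center}
While this holds and $x$ meets $K_l$, case (S) or (X) applies for either
parity, and $x\in\cL_l$. The invariant holds at $t_0$. Consider a later ring at
time $t$, and assume that the invariant held before it.

We first check the tokens of type $\eps$. If $t\le t_0+h\tau$, apply (E3) to
$P_{-1}^\eps$ and $[t_0-\tau,t_0]$. The resulting token is present at $t_0$, and
it does not ring again by time $t$, because $(h+1)\tau\le1$. If $t>t_0+h\tau$,
then by (E2) the interval $[t-h\tau,t]$ has a subinterval of length $\tau$ with
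no tick in its interior. Let $q'$ be the head there. By (E3), some token of
$P_{q'-1}^\eps$ rings there at parity $\eps$. It is present after this ring, and
it does not ring again by time $t$.

The head can only be affected by a tick. Suppose that the tick at time $t$
raises $q(t)$ from $q$ to $q+1$. It deletes $a_{l,q}$. Since
$V_{l,q}\setminus V_{l,q+1}=P_{q-h}\cup\{a_{l,q}\}$, we need that
\[
a_{l,q+1}\in x\qquad\text{and}\qquad x\cap P_{q-h}=\emptyset.
\]
While the head is one of $q-h+2,\ldots,q$, the trigger $a_{l,q+1}$ can only be
added, and the tokens of $P_{q-h}$ can only be deleted. If $q\le h-2$, this has
been so since $t_0$, when both requirements were met. If $q\ge h-1$, this
period runs from the first to the last of $h$ consecutive ticks. By (E2) it is
longer than $2w$, so by (E1) all these coordinates ring during it. This proves
the invariant.

\emph{The key.} Suppose that $x$ first becomes disjoint from $K_l$ at a time
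$t>t_0$. At any moment in $(t_0,t]$ that is not an alarm time, the head $q$ has
been constant for time $\tau$. By (E3), $x$ then meets both $P_{q-1}^0$ and
$P_{q-1}^1$, so case (S) applies. A key element that rings at such a moment is
present afterwards. Therefore the last ring of each key element up to time $t$
was at an alarm time. By (E1), all these rings lie in $[t-w,t]$, which
contradicts (E4). So the key survives, and $x$ stays in $\cL_l$ up to time
$\sigma+T_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nice}]
If $\sigma_{m+1}\le T/2$, then at least $m/2$ stages start by time $T/2$ and
last less than $T_0$. By Claim~\ref{cl:stage} and Markov's inequality, this has
probability at most $2/5$. So, with overall probability at least $1/2$, the
parity is fair and $x\neq\emptyset$ on $[0,T/2]$. Then RE makes at least
\[
\Bigl\lfloor\frac{Tn}{2w}\Bigr\rfloor
=\Bigl\lfloor\frac{mn}{20}\,\mu^{-(i-1)}\Bigr\rfloor\ \ge\ 2\mu^{-(i+1)}
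\]
steps, where we used $n\ge m\ge320/\mu$. This proves (a).

The upper bound in (b) is~\eqref{eq:upper}. The lower bound follows from (a)
for $i\le n^{1/4}$, from Lemma~\ref{lem:large} for $n^{1/4}\le i\le n/3$, and
from monotonicity in $i$ for the remaining values.
\end{proof}

\section{Conclusions}

The worst-case running time of Random Edge on AUSO is $2^{\Theta(n)}$. Niceness
describes the whole transition to this behavior. The worst case over $i$-nice
AUSO is polynomial exactly when $i$ is bounded, and it is $2^{o(n)}$ exactly
when $i=o(n/\log n)$.

Three questions remain open. First, we have not determined the base of the
exponential. Our constant is close to $1$, and we made no attempt to optimize
it. Second, for fixed $i\ge2$, a factor of $(\log n)^{3(i+1)}$ separates
Theorem~\ref{thm:nice}(a) from the upper bound, and we do not know whether
$\RE(n,i)=\Theta(n^{i+1})$. Third, our orientations are abstract, and we do not
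claim that they arise from linear programs. There, Friedmann, Hansen and
Zwick~\cite{fhz} proved a subexponential lower bound. Theorem~\ref{thm:exp}
shows that a subexponential upper bound for Random Edge on linear programs
would have to use more than acyclicity and the unique sink property.

\begin{thebibliography}{99}

\bibitem{bp}
J.~Balogh and R.~Pemantle.
The Klee--Minty random edge chain moves with linear speed.
\emph{Random Structures \& Algorithms}, 30(4):464--483, 2007.

\bibitem{fhz}
O.~Friedmann, T.~D.~Hansen, and U.~Zwick.
Subexponential lower bounds for randomized pivoting rules for the simplex
algorithm. In \emph{STOC 2011}, pages 283--292.

\bibitem{g02}
B.~G\"artner.
The Random-Facet simplex algorithm on combinatorial cubes.
\emph{Random Structures \& Algorithms}, 20(3):353--381, 2002.

\bibitem{gt}
B.~G\"artner and A.~Thomas.
The niceness of unique sink orientations. arXiv:1606.07709, 2016.

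\bibitem{hpz}
T.~D.~Hansen, M.~Paterson, and U.~Zwick.
Improved upper bounds for Random-Edge and Random-Jump on abstract cubes.
In \emph{SODA 2014}, pages 874--881.

\bibitem{hz16}
T.~D.~Hansen and U.~Zwick.
Random-Edge is slower than Random-Facet on abstract cubes.
In \emph{ICALP 2016}, LIPIcs 55, pages 51:1--51:14.

\bibitem{hz26}
T.~D.~Hansen and U.~Zwick.
An improved randomized algorithm for finding sinks of acyclic unique sink
orientations of the binary hypercube. arXiv:2610.22546, 2026.

\bibitem{kalai}
G.~Kalai.
A subexponential randomized simplex algorithm.
In \emph{STOC 1992}, pages 475--482.

\bibitem{mat}
J.~Matou\v{s}ek.
The number of unique-sink orientations of the hypercube.
\emph{Combinatorica}, 26(1):91--99, 2006.

\bibitem{msw}
J.~Matou\v{s}ek, M.~Sharir, and E.~Welzl.
A subexponential bound for linear programming.
\emph{Algorithmica}, 16(4/5):498--516, 1996.

\bibitem{ms}
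J.~Matou\v{s}ek and T.~Szab\'o.
RANDOM EDGE can be exponential on abstract cubes.
\emph{Advances in Mathematics}, 204(1):262--277, 2006.

\bibitem{morris}
W.~D.~Morris, Jr.
Randomized pivot algorithms for P-matrix linear complementarity problems.
\emph{Mathematical Programming}, 92(2):285--296, 2002.

\bibitem{ss}
I.~Schurr and T.~Szab\'o.
Finding the sink takes some time: An almost quadratic lower bound for finding
the sink of unique sink oriented cubes.
\emph{Discrete \& Computational Geometry}, 31(4):627--642, 2004.

\bibitem{stiwat}
A.~Stickney and L.~Watson.
Digraph models of Bard-type algorithms for the linear complementarity problem.
\emph{Mathematics of Operations Research}, 3(4):322--333, 1978.

\bibitem{sw}
T.~Szab\'o and E.~Welzl.
Unique sink orientations of cubes. In \emph{FOCS 2001}, pages 547--555.

\bibitem{welzl}
E.~Welzl.
$i$-Niceness. Workshop problem, ETH Z\"urich, 2001.

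\end{thebibliography}

\end{document}
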